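\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cO}{\mathcal O}
\newcommand{\ket}[1]{\lvert #1\rangle}
\newcommand{\DFT}{\mathrm{DFT}}
\newcommand{\GIP}{\mathrm{GIP}}
\DeclareMathOperator{\crank}{crank}
\DeclareMathOperator{\ev}{ev}

\title{Polynomial-Rank Matrix Rigidity for Explicit Matrices\\ and the Discrete Fourier Transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $\varepsilon>0$, we give explicit $N\times N$ matrices whose rank
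stays above $N^{1/2-\varepsilon}$ unless a $1-o(1)$ fraction of their entries
is changed. The construction works over $\F_2(t)$, and over $\mathbb R$ and
$\C$ with entries in a number field of polynomial degree. We prove the same
conclusion for the Discrete Fourier Transform over $\C$ at rank
$N^{\Omega(1)}$. As far as we know, constant-fraction rigidity for an explicit
family had previously been proved only up to rank $2^{O(\sqrt{\log N})}$, over
any field. The proofs combine Galois conjugation and a commutator identity with
OpenAI's recent theorem on Euclidean tensor prices.
\end{abstract}

\section{Introduction}\label{sec:introduction}

Given a matrix $M$ over a field $F$ and a real number $r\ge0$, the rigidity
$R_M^F(r)$ is the Hamming distance from $M$ to the nearest matrix over $F$ of
rank at most $r$. Valiant~\cite{Valiant} and Razborov~\cite{Razborov} showed
that sufficiently rigid \emph{explicit} matrices\footnote{We require that the
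matrix can be written down in deterministic time polynomial in its size.
Entries are written densely: a polynomial as the list of all its coefficients,
and an algebraic number as its coordinate vector in one number field containing
all the entries. In particular, that field must have polynomial degree.} would
give lower bounds for linear circuits and for communication protocols.
Alman~\cite{Alman} singled out the following measure of progress: over any
choice of field, what is the largest rank $r(N)$ at which an explicit family of
$N\times N$ matrices can be shown to have \emph{constant-fraction rigidity},
meaning $R(r)=\Omega(N^2)$?

For about three decades the answer was
$\Theta(\log N)$~\cite{Friedman,SSS,AlmanLiang}. Alman raised it to
$\Theta(\log^2N)$ using the Walsh--Hadamard Transform over $\F_3$. Cao, Qi, and
Wang~\cite{CQW} then applied a theorem of OpenAI~\cite{OpenAI} on the
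asymptotic spectrum of tensors to reach rank $2^{\sqrt{\log N}}$, which is
enough for Razborov's program; see~\cite{Wunderlich} for related work of
Kominers and Thaler. Their bound holds for the character table of every finite
abelian group. For the Walsh--Hadamard Transform it is nearly the truth, since
changing one percent of the entries can bring the rank down to
$2^{O(\sqrt{\log N}\log\log N)}$ over any field~\cite{AlmanWilliams}.

We show that other explicit matrices have constant-fraction rigidity at
polynomial rank, and that the fraction can be $1-o(1)$. Fix integers $p\ge1$
and $K\ge2$; the main case is $p=1$, which gives square matrices. Let $q$ be
the least prime greater than $K^{p+1}$. For a growing integer $m$, put
$$
 \cX=(\Z_{K^p})^m,\qquad \cY=(\Z_K)^m,\qquad N=K^m,\qquad
 D=mK^{p+1},\qquad Q=q^D,
$$
so that $Q=N^{O(1)}$. Number the triples
$(j,u,v)\in[m]\times\Z_{K^p}\times\Z_K$ lexicographically as
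$\iota(j,u,v)\in\{0,\ldots,D-1\}$. For $\theta\in F$, define the $N^p\times N$
matrix $M_\theta\in F^{\cX\times\cY}$ by
\begin{equation}\label{eq:matrix}
 M_\theta[x,y]=\theta^{\,e(x,y)},\qquad
 e(x,y)=\sum_{j=1}^m q^{\iota(j,x_j,y_j)}<Q.
\end{equation}
By the \emph{degree} of $\theta$ we mean its degree over the prime field of
$F$, which is $\infty$ if $\theta$ is transcendental.

\begin{theorem}\label{thm:main}
For every $\varepsilon\in(0,1/2)$ and integer $p\ge1$, there are $c>0$ and
$K_0$ such that the following holds for each $K\ge K_0$ and all sufficiently
large $m$. If $K\ne0$ in $F$ and $\theta\in F$ has degree at least $Q$, then
$$
 R_{M_\theta}^F\bigl(N^{\frac{p}{p+1}-\varepsilon}\bigr)
 \ge(1-N^{-c})\,N^{p+1}.
$$
In particular, for $p=1$,
$$
 R_{M_\theta}^F\bigl(N^{1/2-\varepsilon}\bigr)\ge N^2-N^{2-c}.
$$
\end{theorem}

For example, one may take $\theta=t\in\F_2(t)$ with $K$ odd, so that the
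entries are monomials of polynomial degree. Over $\mathbb R$ or $\C$ one may
take $\theta=2^{1/Q}$, so that the entries lie in $[1,2)$. There is no
restriction on the values written into the changed entries. With $p$ large, the
theorem gives polynomially many explicit vectors in $F^N$ such that every
subspace of dimension $N^{1-\varepsilon}$ is at Hamming distance $(1-o(1))N$
from almost all of them. Such rigid sets were introduced by Alon, Panigrahy,
and Yekhanin~\cite{APY}.

Earlier quadratic bounds at polynomial rank used much less explicit entries.
Lokam obtained rank $\Omega(\sqrt N)$ for Vandermonde matrices with $N$
algebraically independent nodes~\cite{Lokam2000}, and linear rank is known when
the entries generate a number field of at least exponential
degree~\cite{Lokam2006,KLPS}. Over $\F_2$, Goldreich and Tal~\cite{GT} proved
that random Toeplitz matrices, which take $2N-1$ random bits, have rigidity
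$\Omega(N^2/\log N)$ at rank $\sqrt N$. There are also constructions that use
an NP oracle~\cite{AlmanChen,BHPT}.

Our second result concerns the Discrete Fourier Transform,
$\DFT_N[x,y]=e^{2\pi\mathrm i xy/N}$ for $x,y\in\Z_N$.

\begin{theorem}\label{thm:dft}
There is an absolute constant $c>0$ such that, for every sufficiently large
integer $N$,
$$
 R_{\DFT_N}^{\C}(N^c)\ge N^2-N^{2-c}.
$$
\end{theorem}

The constant $c$ that we obtain is very small. Even so, the theorem shows that
the Fourier transforms of $\Z_{2^n}$ and of $\Z_2^n$ have very different
rigidity, although the two shared the same best known lower bound~\cite{CQW}
and neither is rigid in Valiant's sense~\cite{AlmanWilliams,DvirLiu}.

We also improve the known bounds above rank $\sqrt N$. At rank $N^\alpha$, the
best previous bound for an explicit family that we are aware of is
$N^{1+\sqrt{1-\alpha^2}-o(1)}$~\cite[Theorem~1.2]{CQW}.

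\begin{theorem}\label{thm:high}
For every $\varepsilon\in(0,1/2)$ there is $K_0$ such that the following holds
for $p=1$, each $K\ge K_0$, and all sufficiently large $m$. For $F$ and
$\theta$ as in Theorem~\ref{thm:main} and every $\alpha\in[1/2,1-\varepsilon]$,
$$
 R_{M_\theta}^F(N^\alpha)\ge N^{1+2\sqrt{\alpha(1-\alpha)}-\varepsilon}.
$$
\end{theorem}

Since $4\alpha(1-\alpha)>1-\alpha^2$ for $1/3<\alpha<1$,
Theorems~\ref{thm:main} and~\ref{thm:high} together give a polynomial
improvement at every fixed $\alpha\in(0,1)$.

Our results have three limitations. First, they need elements of large degree,
so they do not give rigid matrices over $\mathbb Q$ or over a fixed finite
field. Second, they do not reach Valiant's parameters. Indeed, $M_\theta$ is a
Kronecker product of constant-size matrices, and such products are not Valiant
rigid~\cite{Kivva}. Third, like the results of~\cite{CQW}, all three theorems
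use OpenAI's theorem, from a recent preprint, as a black box. We state exactly
what we use as Theorem~\ref{thm:prices}.

\paragraph*{Notation}
We write $\log$ for the binary logarithm, $n=\log N$, $[m]=\{1,\ldots,m\}$, and
$\Z_d=\Z/d\Z$. For finitely many points in the Euclidean plane, $\delta(\cdot)$
denotes half the perimeter of their convex hull. Thus $\delta(a,b)=|a-b|$ and
$\delta(a,b,z)=\frac12(|a-b|+|b-z|+|z-a|)$. We fix the points
$$
 O=(0,0),\qquad A=(-1,0),\qquad B=(1,0).
$$

\section{The organizing price inequality}\label{sec:organizing}

Let $\Bbbk$ be an algebraically closed field in which $K\ne0$. A \emph{placed
tensor} is a tensor over $\Bbbk$ each of whose finite-dimensional factors is
assigned to a point of the plane, called its \emph{site}. Factors at the same
site are grouped by tensor product. We write $\ket{i}_z$ for the $i$th basis
vector of a factor at $z$. A \emph{$d$-valued label} on a finite set $S$ of
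sites is the tensor $\sum_{i=1}^d\bigotimes_{z\in S}\ket{i}_z$.

The next theorem is the planar case of the price system constructed
in~\cite{OpenAI} and a companion preprint. We quote it from
\cite[Theorem~2.1 and the discussion following it]{CQW}.

\begin{theorem}[OpenAI]\label{thm:prices}
One can assign a real price $P(T)$ to every nonzero placed tensor $T$ over
$\Bbbk$, with $P(0)=-\infty$, so that the following hold.
\begin{enumerate}
\item[\textup{(P1)}] $P(T\otimes T')=P(T)+P(T')$. Applying a linear map at each
site does not increase the price, and unused sites do not affect it.
\item[\textup{(P2)}] A $d$-valued label on $S$ has price $\delta(S)\log d$.
\item[\textup{(P3)}] If $T_1,\ldots,T_s$ have the same format on a set $S$ of at
least two sites, then $P(T_1+\cdots+T_s)\le\max_iP(T_i)+\delta(S)\log s$.
\item[\textup{(P4)}] If a $d$-valued index takes the same value at sites $a$ and
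$b$ throughout the support of $T$, then appending a copy of it at $z$ increases
the price by at most $\frac12(|a-z|+|b-z|-|a-b|)\log d$.
\end{enumerate}
\end{theorem}

We call the maps in (P1) \emph{local}. A local map can, for instance, multiply
each term by a function of the indices present at one site, or erase a copy of
an index by sending every $\ket{i}$ to $1$.

We apply the prices to a version of $M_\theta$ whose entries are operators.
Introduce $D$ variables $t_{j,u,v}$, one for each triple $(j,u,v)$. Let $V$ and
$V^+$ be the spaces of polynomials over $\Bbbk$ whose degree in each variable
is at most $q-2$ and at most $q-1$, respectively. Since $q-1\ge K^{p+1}$,
\begin{equation}\label{eq:dims}
 \dim V^+=Q,\qquad
 \dim V=Q\Bigl(1+\frac1{q-1}\Bigr)^{-D}\ge Qe^{-m}.
\end{equation}
An \emph{array} $Z$ assigns a linear map $Z[x,y]:V\to V^+$ to each
$(x,y)\in\cX\times\cY$. The array of interest is
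$$
 W[x,y]=\text{multiplication by the monomial }\prod_{j=1}^m t_{j,x_j,y_j}.
$$
Given four points $X_1,X_2,Y_1,Y_2$ in the plane, define the placed tensor
$$
 T(Z)=\sum_{x\in\cX,\,y\in\cY}
 \ket{x}_{X_1}\ket{x}_{X_2}\ket{y}_{Y_1}\ket{y}_{Y_2}\otimes Z[x,y],
$$
where $Z[x,y]\in V^*\otimes V^+$ has its input factor $V^*$ at $A$ and its
output factor $V^+$ at $B$. Also set
$$
 \Lambda(z)=pn\,\delta(X_1,X_2,z)+n\,\delta(Y_1,Y_2,z).
$$
This is the price of a row label and a column label that meet at the point $z$.

\begin{lemma}[Price of the monomial array]\label{lem:organizing}
Suppose that $X_1,X_2$ are linearly independent vectors, and so are $Y_1,Y_2$.
Let $\Delta=\delta(A,B,\pm X_1,\pm X_2,\pm Y_1,\pm Y_2)$. Then
\begin{equation}\label{eq:organizing}
 P(T(W))\ge 2\log Q+2\Lambda(O)-\max\{\Lambda(A),\Lambda(B)\}-(\Delta+3)m.
\end{equation}
\end{lemma}

In our applications $\Lambda$ takes nearly equal values at $A$, $O$, and $B$,
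and $m=n/\log K$ is small compared with $n$. The lemma then says that there is
no way to build $T(W)$ that is much cheaper than bringing $x$ and $y$ together
at one point of the segment $AB$.

A low-rank approximation of $M_\theta$ will provide such a way, in which $x$
acts only at $A$ and $y$ acts only at $B$. Subsection~\ref{subsec:galois} turns
the approximation of $M_\theta$ into one of $W$,
Subsection~\ref{subsec:cover} removes its errors, and
Subsection~\ref{subsec:price} compares prices. Sections~\ref{sec:dft}
and~\ref{sec:high} reuse these steps for Theorems~\ref{thm:dft}
and~\ref{thm:high}. Lemma~\ref{lem:organizing} is proved in
Section~\ref{sec:organizing-proof}, from the relation $\partial t-t\partial=1$.

We will often use the following consequence of
$\sqrt{\rho^2+h}\le\rho+h/(2\rho)$:
\begin{equation}\label{eq:distance}
 |U-z|\le\rho-\frac{\langle U,z\rangle}{\rho}+\frac1{2\rho}
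 \qquad\text{if }|U|=\rho\text{ and }|z|=1.
\end{equation}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main-proof}

Let $\Bbbk$ be an algebraic closure of $F$. An array $Z$ has \emph{width} at
most $w$ if there are a vector space $H$ of dimension at most $w$ and linear
maps $\Phi_x:V\to H$ and $\Psi_y:H\to V^+$ such that $Z[x,y]=\Psi_y\Phi_x$ for
all $x,y$.

\subsection{Galois conjugates share their errors}\label{subsec:galois}

\begin{lemma}[From a matrix to an array]\label{lem:galois}
Suppose that $\theta$ has degree at least $Q$, and that a matrix $L$ of rank at
most $r$ agrees with $M_\theta$ on $G\subseteq\cX\times\cY$. Then some array of
width at most $rQ$ agrees with $W$ on $G$.
\end{lemma}

\begin{proof}
There are automorphisms $\sigma_1,\ldots,\sigma_Q$ of $\Bbbk$ for which the
elements $\theta_i=\sigma_i(\theta)$ are distinct. Indeed, if $\theta$ is
algebraic over the prime field $F_0$, then it has at least $Q$ conjugates under
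automorphisms of $\overline{F_0}$, because $F_0$ is perfect. If it is
transcendental, use the automorphisms $\theta\mapsto\theta+a$ of
$\overline{F_0}(\theta)$, for $a\in\overline{F_0}$. In both cases the
automorphisms extend to the algebraically closed field $\Bbbk$.

Applying $\sigma_i$ to the entries of $L$ gives a matrix $L_i$ of the same
rank, which agrees with $M_{\theta_i}$ on the \emph{same} set $G$. Write
$L_i[x,y]=\sum_{h\le r}a_{i,h}(x)b_{i,h}(y)$.

The substitution $t_{j,u,v}\mapsto t^{q^{\iota(j,u,v)}}$ maps $V^+$ bijectively
onto the univariate polynomials of degree less than $Q$. Following it by
evaluation at $\theta_1,\ldots,\theta_Q$ gives an isomorphism
$\ev:V^+\to\Bbbk^Q$. By \eqref{eq:matrix}, for every $f\in V$,
$$
 \ev(W[x,y]f)_i=M_{\theta_i}[x,y]\,\ev(f)_i.
$$
Let $H$ have coordinates indexed by the pairs $(i,h)$, and define
$$
 (\Phi_xf)_{i,h}=a_{i,h}(x)\ev(f)_i,\qquad
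 \Psi_yg=\ev^{-1}\Bigl(\Bigl(\sum_hb_{i,h}(y)\,g_{i,h}\Bigr)_{i\le Q}\Bigr).
$$
Then $\ev(\Psi_y\Phi_xf)_i=L_i[x,y]\ev(f)_i$, so $\Psi_y\Phi_x=W[x,y]$ for
$(x,y)\in G$.
\end{proof}

\subsection{Covering the errors by translates}\label{subsec:cover}

If $G$ has density $\gamma>0$ in a finite abelian group $\Gamma$, then $s$
random translates of $G$ miss at most $|\Gamma|e^{-\gamma s}$ points in
expectation. Hence $\Gamma$ can be partitioned into
\begin{equation}\label{eq:cover}
 s\le1+\gamma^{-1}\ln|\Gamma|
\end{equation}
parts, each contained in a translate of $G$.

An \emph{$(s,r)$-decomposition} of $W$ is an identity
$$
 W[x,y]=\sum_{i=1}^s\mu_i(x,y)\,Z_i[x,y]
 \qquad\text{for all }(x,y)\in\cX\times\cY,
$$
where each $\mu_i:\cX\times\cY\to\Bbbk$ is an arbitrary function and each $Z_i$
is an array of width at most $rQ$.

\begin{lemma}[Removing the errors]\label{lem:cover}
If an array $Z$ of width at most $rQ$ agrees with $W$ on a set $G$ of density
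$\gamma>0$, then $W$ has an $(s,r)$-decomposition with $s\le1+(p+1)n/\gamma$.
\end{lemma}

\begin{proof}
For $(a,b)\in\cX\times\cY$, let $\pi$ rename each variable $t_{j,u,v}$ as
$t_{j,u+a_j,v+b_j}$. This preserves $V$ and $V^+$, and
$W[x,y]=\pi W[x-a,y-b]\pi^{-1}$. So the array $\pi Z[x-a,y-b]\pi^{-1}$ has width
at most $rQ$ and agrees with $W$ on $G+(a,b)$. Now use \eqref{eq:cover}, and
let the $\mu_i$ be the indicator functions of the parts.
\end{proof}

\subsection{The price of a decomposition}\label{subsec:price}

\begin{proposition}\label{prop:decomposition}
If $W$ has an $(s,r)$-decomposition, then for every real $\rho\ge1$,
$$
 \log r+(\rho+2)\Bigl(\frac{\log s}2+m\Bigr)
 \ge\frac{pn}{p+1}-\frac{(p+1)n}{4\rho}.
$$
\end{proposition}

\begin{proof}
Let $\kappa=(p-1)/(p+1)$ and $U=\rho\,(\kappa,\sqrt{1-\kappa^2})$. Choose
$$
 X_1=Y_1=U,\qquad X_2=A,\qquad Y_2=B.
$$
Put $d_A=|U-A|$, $d_B=|U-B|$, and $\tau=\delta(A,B,U)=1+(d_A+d_B)/2$. By
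\eqref{eq:distance},
$$
 d_A\le\rho+\kappa+\frac1{2\rho},\qquad
 d_B\le\rho-\kappa+\frac1{2\rho},\qquad
 \tau\le\rho+1+\frac1{2\rho}.
$$

We first bound $P(T(W))$ from above. Consider one term
$\mu(x,y)\Psi_y\Phi_x$ of the decomposition. Take a label $x$ on $\{U,A\}$, a
label $y$ on $\{U,B\}$, and a label on $\{A,B\}$ indexing a basis of $H$; the
last of these is the identity map of $H$. Compose this identity map with
$\Phi_x$ at $A$ and with $\Psi_y$ at $B$, and multiply by $\mu(x,y)$ at $U$.
These operations are local, and they produce the tensor of the term. By
(P1)--(P3),
\begin{equation}\label{eq:upper}
 P(T(W))\le pn\,d_A+n\,d_B+2\log(rQ)+(\rho+2)\log s.
\end{equation}

Next we evaluate the bound of Lemma~\ref{lem:organizing}. We have
$$
 2\Lambda(O)=(p+1)n(\rho+1)+pn\,d_A+n\,d_B,
$$
while $\Lambda(A)=pn\,d_A+n\tau$ and $\Lambda(B)=pn\tau+n\,d_B$. Our choice of
$\kappa$ gives $p(1-\kappa)=1+\kappa=2p/(p+1)$, so
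$$
 \max\{\Lambda(A),\Lambda(B)\}
 \le(p+1)n\Bigl(\rho+1+\frac1{2\rho}\Bigr)-\frac{2pn}{p+1}.
$$
The points $A,U,B,-U$ form a parallelogram, so $\Delta=d_A+d_B\le2\rho+1$.
Therefore
\begin{equation}\label{eq:lower}
 P(T(W))\ge pn\,d_A+n\,d_B+2\log Q+\frac{2pn}{p+1}
 -\frac{(p+1)n}{2\rho}-(2\rho+4)m.
\end{equation}
Comparing \eqref{eq:upper} with \eqref{eq:lower} and dividing by two proves the
proposition.
\end{proof}

\subsection{Combining the bounds}\label{subsec:combine}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set
$$
 \rho=\frac{p+1}{\varepsilon},\qquad
 K_0=2^{4(\rho+2)/\varepsilon},\qquad
 c=\frac{\varepsilon}{2(\rho+2)}.
$$
Suppose that a matrix of rank at most $r=N^{p/(p+1)-\varepsilon}$ agrees with
$M_\theta$ on more than an $N^{-c}$ fraction of the entries. By
Lemmas~\ref{lem:galois} and~\ref{lem:cover}, $W$ has an $(s,r)$-decomposition
with $s\le1+(p+1)nN^c$. Since $(\rho+2)m\le\varepsilon n/4$ for $K\ge K_0$,
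Proposition~\ref{prop:decomposition} gives
$$
 \frac{\rho+2}2\log s
 \ge\varepsilon n-\frac{\varepsilon n}4-\frac{\varepsilon n}4
 =\frac{\varepsilon n}2.
$$
Thus $s\ge N^{2c}$, which is a contradiction for large $m$.
\end{proof}

\paragraph{Comparison with prior rigidity lower bounds.}
Alman~\cite{Alman} counts the possible outputs of a low-rank matrix over a
finite field. The algebraic arguments of~\cite{Lokam2000,Lokam2006,KLPS} show
that the unchanged entries satisfy a polynomial relation, and then choose
entries that satisfy none. We use the degree of $\theta$ for a different
purpose, which is to obtain polynomially many approximations with one common
error set. Cao, Qi, and Wang~\cite{CQW} bound the price of a single scalar
matrix in terms of its rank and the size of its support. We instead price a
whole family of conjugates at once. The space $V$ that holds this family is far
larger than the matrix, but its contribution $2\log Q$ cancels between
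\eqref{eq:upper} and \eqref{eq:lower}. The use of translates follows the random
self-reduction in~\cite{AlmanWilliams}.

\section{Proof of Theorem~\ref{thm:dft}}\label{sec:dft}

In this section $\Bbbk=\C$. For a complex function $f(x,y,z)$ on a product of
three finite sets, the \emph{cylinder rank} $\crank f$, also known as the
Bhattacharya--Mesner rank, is the least $s$ for which one can write
$$
 f(x,y,z)=\sum_{i=1}^s\mu_i(x,y)\,a_i(x,z)\,b_i(y,z).
$$
It is subadditive, and it is submultiplicative under pointwise products. It
does not increase when each of the three arguments is replaced by a function of
a corresponding new argument.

We will show that an approximation of $\DFT_N$ makes the cylinder rank of
$$
 f_N(x,y,z)=\zeta^{xyz},\qquad \zeta=e^{2\pi\mathrm i/N},\quad x,y,z\in\Z_N,
$$
small. We then reduce the generalized inner product to $f_N$, and bound the
former using Proposition~\ref{prop:decomposition}.

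\subsection{Two cylinder rank bounds}

\begin{lemma}\label{lem:dft-crank}
If a complex matrix of rank at most $r\ge1$ agrees with $\DFT_N$ on a set $G$ of
density $\gamma>0$, then $\crank f_N\le(1+2\gamma^{-1}\ln N)\,r^3$.
\end{lemma}

\begin{proof}
For each unit $z\in\Z_N$, some automorphism of $\C$ sends $\zeta$ to $\zeta^z$.
It turns the given matrix into one of the same rank that agrees with
$(\zeta^{xyz})_{x,y}$ on $G$.

Every $z\in\Z_N$ is a sum of two or of three units. Indeed, modulo an odd prime
power one of $z-1$ and $z+1$ is a unit, so every residue is a sum of two units,
and hence also of three. Modulo a power of two, even residues are sums of two
units and odd residues are sums of three. The Chinese remainder theorem
combines these cases. Taking entrywise products, we get for every $z\in\Z_N$ a
matrix $L_z$ of rank at most $r^3$ that agrees with $(\zeta^{xyz})_{x,y}$ on
$G$.

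For $(x,y)\in G+(a,b)$ and every $z$,
$$
 \zeta^{xyz}=L_z[x-a,y-b]\cdot\zeta^{(x-a)bz}\cdot\zeta^{ayz}.
$$
The right side has cylinder rank at most $r^3$. Multiply by the indicator
functions of the parts in \eqref{eq:cover} and sum.
\end{proof}

For a prime $q$, let $\omega=e^{2\pi\mathrm i/q}$ and define
$\GIP_\ell(u,v,w)=\omega^{\sum_{i}u_iv_iw_i}$ for $u,v,w\in\F_q^\ell$.

\begin{lemma}\label{lem:gip}
There are an odd prime $q$ and a constant $c_0>0$ such that
$\crank\GIP_\ell\ge2^{c_0\ell}$ for all sufficiently large $\ell$.
\end{lemma}

\begin{proof}
Consider the array $W$ with $p=1$, $K=2^{24}$, and $m=\lfloor\ell/K^2\rfloor$,
so that $q$ is the least prime above $K^2$ and $D\le\ell$. Index the
coordinates of $\F_q^D$ by triples $(j,g,h)\in[m]\times\Z_K\times\Z_K$.
Evaluation at the points $t_{j,g,h}=\omega^{w_{j,g,h}}$, for $w\in\F_q^D$, is an
isomorphism $\ev:V^+\to\C^Q$. At the point indexed by $w$, the monomial
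$\prod_jt_{j,x_j,y_j}$ takes the value $\GIP_D(u(x),v(y),w)$, where
$$
 u(x)_{j,g,h}=\mathbf 1_{\{x_j=g\}},\qquad v(y)_{j,g,h}=\mathbf 1_{\{y_j=h\}}.
$$
With $s=\crank\GIP_\ell$, we can therefore write this value as
$\sum_{i\le s}\mu_i(x,y)a_i(x,w)b_i(y,w)$. The arrays
$$
 Z_i[x,y]=\ev^{-1}\circ\operatorname{diag}(b_i(y,\cdot))
 \circ\operatorname{diag}(a_i(x,\cdot))\circ\ev|_V
$$
have width at most $Q$, and they give an $(s,1)$-decomposition of $W$.
Proposition~\ref{prop:decomposition}, with $\rho=4$ and $n=24m$, yields
$3\log s+6m\ge9m$. So $\log s\ge m$, and we may take $c_0=2^{-49}$.
\end{proof}

\subsection{Packing many products into one}

We next pack $\Omega(\log N)$ independent products modulo $q$ into one product
modulo $N$. The construction is an integer analogue of the reverse
multiplication-friendly embeddings of Cascudo, Cramer, Xing, and
Yuan~\cite{CCXY}. It uses class field towers in the manner of number field
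codes~\cite{Guruswami}. We need two classical facts.

The first follows from the Golod--Shafarevich theorem~\cite{GS}, in its form
with prescribed split primes (see~\cite{Guruswami}). \emph{For every odd prime
$q$ there is $\beta\ge1$ such that, for every power of two $d\ge2$, there is a
totally real number field of degree $d$ and discriminant at most $\beta^d$ in
which $q$ splits completely.} For instance, start from a real quadratic field
whose discriminant is a product of twenty primes congruent to $1$ modulo $4q$.
Its maximal totally real unramified pro-$2$ extension in which both primes
above $q$ split completely is infinite, and one takes finite subextensions.

The second is Banaszczyk's transference theorem~\cite{Banaszczyk}. \emph{The
covering radius of a lattice in $\mathbb R^d$, multiplied by the length of a
shortest nonzero vector of the dual lattice, is at most $d$.}

\begin{lemma}[Packing]\label{lem:packing}
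For every odd prime $q$ there is $b\ge1$ with the following property. Let
$k\ge1$, let $d\ge2$ be a power of two, and suppose that
\begin{equation}\label{eq:room}
 N\ge kq^3(2kb)^{9d/2}.
\end{equation}
Then there is a map $\phi:\F_q^d\to\Z$ such that, for all
$u^{(i)},v^{(i)},w^{(i)}\in\F_q^d$, the residue
\begin{equation}\label{eq:packed}
 \sum_{i=1}^k\phi(u^{(i)})\,\phi(v^{(i)})\,\phi(w^{(i)})\pmod N
\end{equation}
determines $\sum_{i=1}^k\sum_{j=1}^du^{(i)}_jv^{(i)}_jw^{(i)}_j\in\F_q$.
\end{lemma}

\begin{proof}
Take a field of degree $d$ from the first fact. Its real embeddings $\sigma$
realize its ring of integers $\cO$ as a lattice in $\mathbb R^d$. The dual
lattice is the inverse different. Its nonzero elements have field norm at least
$\beta^{-d}$ in absolute value, and hence length at least $\sqrt d/\beta$ by the
AM--GM inequality. So $\cO$ has covering radius at most $\beta\sqrt d$. Since
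$q$ splits completely, $\cO/q\cO\cong\F_q^d$ as rings. Every $u\in\F_q^d$ thus
has a lift $\hat u\in\cO$ with
$$
 \frac1d\sum_\sigma\sigma(\hat u)^2\le b:=(q\beta)^2.
$$
Let $\mathfrak q$ be a prime ideal above $q$, and let $h$ be the least integer
with $q^h>(2kb)^{3d/2}$. Then $\cO/\mathfrak q^h\cong\Z_{q^h}$. Define $\phi(u)$
to be the integer in $[0,q^h)$ that is congruent to $\hat u$ modulo
$\mathfrak q^h$.

The integer sum in \eqref{eq:packed} lies in $[0,kq^{3h})$, and $kq^{3h}\le N$
by \eqref{eq:room}. So its residue modulo $N$ determines it, and hence
determines
$$
 S=\sum_{i=1}^k\hat u^{(i)}\hat v^{(i)}\hat w^{(i)}
$$
modulo $\mathfrak q^h$. We claim that this determines $S$. Suppose that two
sums of this form have difference $\xi\in\mathfrak q^h$. The function
$|\cdot|^{2/3}$ is subadditive, and $|xyz|^{2/3}\le(x^2+y^2+z^2)/3$ for real
$x,y,z$. As $\xi$ is a signed sum of $2k$ products of three lifts,
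$$
 |\operatorname{Norm}\xi|^{2/(3d)}
 \le\frac1d\sum_\sigma|\sigma(\xi)|^{2/3}\le2kb.
$$
Thus $|\operatorname{Norm}\xi|<q^h$. This norm is divisible by $q^h$, so
$\xi=0$. Finally, $S$ modulo $q\cO$ is the vector with coordinates
$\sum_iu^{(i)}_jv^{(i)}_jw^{(i)}_j$, and we add up these coordinates.
\end{proof}

\subsection{Combining the bounds}

\begin{proof}[Proof of Theorem~\ref{thm:dft}]
Take $q$ and $c_0$ from Lemma~\ref{lem:gip}, and $b$ from
Lemma~\ref{lem:packing}. Fix an integer $k$ with $10\log(2kb)\le c_0k/2$. Given
a large $N$, let $d$ be the largest power of two satisfying \eqref{eq:room}. By
maximality, $N<kq^3(2kb)^{9d}\le(2kb)^{10d}$, so
\begin{equation}\label{eq:logN}
 \log N\le c_0kd/2.
\end{equation}
Every function of $\sum_{i\le k}x_iy_iz_i\in\Z_N$ is a linear combination of the
$N$ functions $\prod_{i\le k}f_N(x_i,y_i,az_i)$ with $a\in\Z_N$.
Lemmas~\ref{lem:gip} and~\ref{lem:packing} therefore give
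$$
 2^{c_0kd}\le\crank\GIP_{kd}\le N(\crank f_N)^k.
$$
The left side is at least $N^2$ by \eqref{eq:logN}, so $\crank f_N\ge N^{1/k}$.

Put $c=1/(5k)$. If a matrix of rank at most $N^c$ agreed with $\DFT_N$ in more
than $N^{2-c}$ entries, Lemma~\ref{lem:dft-crank} would give
$\crank f_N\le(1+2\ln N)N^{4c}$. For large $N$ this is less than $N^{1/k}$, a
contradiction.
\end{proof}

\section{Proof of Theorem~\ref{thm:high}}\label{sec:high}

Here we bound the price of the errors directly, in place of covering them by
translates. The two upper bounds below adapt the constructions of
\cite[Section~2.2]{CQW} to arrays.

\begin{proof}
Put
$$
 \eta=\frac{\varepsilon^2}8,\qquad \rho=\frac4\eta,\qquad
 K_0=2^{4(3\rho+3)/\eta},\qquad
 \kappa=2\alpha-1+\eta,\qquad \nu=\sqrt{1-\kappa^2}.
$$
Then $\eta\le\kappa<1$, so $\rho\kappa>1$ and $\nu>0$. Suppose that changing $s$
entries of $M_\theta$ gives rank at most $N^\alpha$. By
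Lemma~\ref{lem:galois}, $W=Z+E$, where $Z$ has width at most $N^\alpha Q$ and
$E[x,y]\ne0$ for at most $s$ pairs $(x,y)$. Choose
$$
 X_1=\rho(-\kappa,\nu),\qquad X_2=\rho(-\kappa,0),\qquad
 Y_1=\rho(\kappa,\nu),\qquad Y_2=\rho(\kappa,0).
$$
Then $\Lambda(O)=n\rho(1+\kappa+\nu)$. Write $P_0=2\log Q+\Lambda(O)$.

By \eqref{eq:distance}, $|X_1-A|+|Y_1-A|\le2\rho+1/\rho$. Also
$|X_2-A|+|Y_2-A|=2\rho\kappa$. Hence
$\Lambda(A)=\Lambda(B)\le\Lambda(O)+n/(2\rho)$. Since
$\Delta=2\rho(\kappa+\nu)\le3\rho$, Lemma~\ref{lem:organizing} gives
\begin{equation}\label{eq:high-W}
 P(T(W))\ge P_0-\frac n{2\rho}-(3\rho+3)m.
\end{equation}

The tensor $T(Z)$ is obtained by local maps from a label $x$ on
$\{X_1,X_2,A\}$, a label $y$ on $\{Y_1,Y_2,B\}$, and a label with at most
$N^\alpha Q$ values on $\{A,B\}$. Each of the two triangles has perimeter at
most $\rho\nu+(\rho\kappa-1)+(\rho-\kappa+\frac1{2\rho})$, so
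\begin{equation}\label{eq:high-Z}
 P(T(Z))\le P_0+2\alpha n-(1+\kappa)n+\frac n{2\rho}
 =P_0-\eta n+\frac n{2\rho}.
\end{equation}

To build $T(E)$, let $O'=(0,1)$. Start with a label on $\{O,O'\}$ that ranges
over the pairs $(x,y)$ in the support of $E$. Its price is at most $\log s$.
Copy $x$ from $O,O'$ to $X_1$, and then from $O,X_1$ to $X_2$. By (P4) and
\eqref{eq:distance}, these two steps cost at most
$$
 \frac n2\bigl(\rho+|X_1-O'|-1\bigr)+\frac n2\bigl(\rho\kappa+\rho\nu-\rho\bigr)
 \le\frac n2\Bigl(\rho(1+\kappa+\nu)-1-\nu+\frac1{2\rho}\Bigr).
$$
Copy $y$ to $Y_1$ and $Y_2$ in the same way. Add the identity map of $V$ on
$\{A,O\}$ and that of $V^+$ on $\{O,B\}$, at a total price of at most $2\log Q$.
Join these two maps at $O$ through $E[x,y]$, and erase the indices at $O$ and
$O'$. This shows that
\begin{equation}\label{eq:high-E}
 P(T(E))\le P_0+\log s-(1+\nu)n+\frac n{2\rho},
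\end{equation}
with $\log0=-\infty$.

By (P3), $P(T(W))\le\max\{P(T(Z)),P(T(E))\}+3\rho$. Together with
\eqref{eq:high-W}--\eqref{eq:high-E}, this gives
$$
 \max\{-\eta n,\ \log s-(1+\nu)n\}
 \ge-\frac n\rho-(3\rho+3)m-3\rho
 \ge-\frac{\eta n}2-3\rho>-\eta n
$$
for large $m$. Hence $\log s>(1+\nu-\eta)n$. Finally,
$\nu^2\ge4\alpha(1-\alpha)-2\eta$, so
$\nu\ge2\sqrt{\alpha(1-\alpha)}-\sqrt{2\eta}$, and
$\eta+\sqrt{2\eta}<\varepsilon$.
\end{proof}

\section{Proof of Lemma~\ref{lem:organizing}}\label{sec:organizing-proof}

We will express two character tables as a signed sum of $2^m$ tensors, each
built from $T(W)$. We first need the price of a character table. For
rectangles this is due to OpenAI (see~\cite[Theorem~2.1]{CQW}). We need it for
parallelograms, so we include a proof, which uses OpenAI's idea of combining
two copies into a weighted swap.

Let $\Gamma=(\Z_d)^m$, where $d\ne0$ in $\Bbbk$. Let $\omega_d\in\Bbbk$ be a
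primitive $d$th root of unity, and put $\chi(u,v)=\omega_d^{u\cdot v}$. For four
points of the plane, define
$$
 C_\Gamma(z_1,z_2;z_3,z_4)=\sum_{u,v\in\Gamma}\chi(u,v)\,
 \ket{u}_{z_1}\ket{u}_{z_2}\ket{v}_{z_3}\ket{v}_{z_4}.
$$

\begin{lemma}[Character table on a parallelogram]\label{lem:character}
If $a,b\in\mathbb R^2$ are linearly independent, then
$$
 P\bigl(C_\Gamma(a,b;-a,-b)\bigr)\ge2\delta(a,b,O)\log|\Gamma|.
$$
\end{lemma}

\begin{proof}
Write $C=C_\Gamma(a,b;-a,-b)$ and $g=\log|\Gamma|$, and let $\lambda>1$. Copy
$u$ to $\lambda a$ and $v$ to $-\lambda b$, and erase the copies at $a$ and
$-b$. This gives $C_1=C_\Gamma(\lambda a,b;-\lambda b,-a)$, and by (P4),
$$
 P(C_1)\le P(C)+\frac g2\Bigl((\lambda-1)(|a|+|b|)
 +|\lambda a-b|+|\lambda b-a|-2|a-b|\Bigr).
$$
Let $z^*=b-a-z$ be the reflection of $z$ through $o=(b-a)/2$. This reflection
exchanges $b$ and $-a$. The reflected tensor
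$C_2=C_\Gamma((\lambda a)^*,-a;(-\lambda b)^*,b)$ can be built from two labels
that both also reach $O^*$, where the coefficient $\chi$ is inserted. Hence
$$
 P(C_2)\le\frac g2\Bigl((\lambda+1)(|a|+|b|)+|\lambda a-b|+|\lambda b-a|\Bigr).
$$

Call the indices of $C_2$ by the names $u',v'$. In $C_1\otimes C_2$, multiply by
$\chi(u,v')$ at $b$ and by $\chi(u',v)$ at $-a$, and erase the indices at these
two sites. What remains has $u,u',v,v'$ at $\lambda a$, $(\lambda a)^*$,
$-\lambda b$, $(-\lambda b)^*$, respectively, with coefficient
$$
 \chi(u+u',v+v')=\frac1{|\Gamma|}\sum_{w,w'\in\Gamma}
 \chi(u+u',w)\,\chi(w',v+v')\,\chi(w',w)^{-1}.
$$
So a Fourier change of basis in each factor, followed by a rescaling, turns it
into
$$
 \sum_{w,w'\in\Gamma}\chi(w',w)^{-1}\,
 \ket{w}_{\lambda a}\ket{w}_{(\lambda a)^*}
 \ket{w'}_{-\lambda b}\ket{w'}_{(-\lambda b)^*}.
$$
The segments carrying $w$ and $w'$ both pass through $o$. By (P4), we can copy
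both indices to $o$ at no cost, cancel the coefficient there, and erase the
copies. This leaves two labels, on segments of lengths $|(2\lambda+1)a-b|$ and
$|(2\lambda+1)b-a|$. Their total price is at most $P(C_1)+P(C_2)$, and so
\begin{align*}
 \frac{P(C)}g\ge|a-b|
 &+\bigl(|(2\lambda+1)a-b|-|\lambda a-b|-\lambda|a|\bigr)\\
 &+\bigl(|(2\lambda+1)b-a|-|\lambda b-a|-\lambda|b|\bigr).
\end{align*}
As $\lambda\to\infty$, we have
$|\lambda a-b|=\lambda|a|-\langle a,b\rangle/|a|+o(1)$. The two brackets
therefore tend to $|a|$ and $|b|$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:organizing}]
For $(x',y')\in\cX\times\cY$ and $j\in[m]$, define the derivation
$$
 \partial_j=\sum_{u\in\Z_{K^p}}\sum_{v\in\Z_K}
 \omega_{K^p}^{\,ux'_j}\,\omega_K^{\,vy'_j}\,
 \frac{\partial}{\partial t_{j,u,v}}.
$$
It depends on $(x',y')$ only through $(x'_j,y'_j)$, and it preserves both $V$
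and $V^+$. For $J\subseteq[m]$, let $\partial_J=\prod_{j\in J}\partial_j$. Write
$t_j$ for multiplication by $t_{j,x_j,y_j}$. On the whole polynomial ring, the
Leibniz rule gives
$$
 \partial_jt_j-t_j\partial_j
 =\omega_{K^p}^{\,x_jx'_j}\,\omega_K^{\,y_jy'_j}\cdot\mathrm{id}.
$$
Operators with different indices $j$ commute. Multiplying these $m$ identities
and restricting to $V$, we obtain
\begin{equation}\label{eq:commutator}
 \sum_{J\subseteq[m]}(-1)^{|J|}\,\partial_{[m]\setminus J}\,W[x,y]\,\partial_J
 =\omega_{K^p}^{\,x\cdot x'}\,\omega_K^{\,y\cdot y'}\cdot I,
\end{equation}
where $I:V\to V^+$ is the inclusion.

For each $J$, define the placed tensor
$$
 T_J=\sum_{x,y,x',y'}
 \ket{x}_{X_1}\ket{x}_{X_2}\ket{y}_{Y_1}\ket{y}_{Y_2}
 \ket{x'}_{-X_1}\ket{x'}_{-X_2}\ket{y'}_{-Y_1}\ket{y'}_{-Y_2}
 \otimes\partial_{[m]\setminus J}W[x,y]\partial_J,
$$
again with $V^*$ at $A$ and $V^+$ at $B$. By \eqref{eq:commutator},
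$$
 \sum_{J\subseteq[m]}(-1)^{|J|}T_J
 =C_{\cX}(X_1,X_2;-X_1,-X_2)\otimes C_{\cY}(Y_1,Y_2;-Y_1,-Y_2)\otimes I.
$$
Up to local maps in both directions, $I$ is a label with $\dim V$ values on
$\{A,B\}$. So (P1), (P2), Lemma~\ref{lem:character}, and \eqref{eq:dims} show
that the right side has price at least $2\Lambda(O)+2\log Q-3m$. By (P3), some
$J$ satisfies
\begin{equation}\label{eq:TJ-lower}
 P(T_J)\ge2\log Q+2\Lambda(O)-(\Delta+3)m.
\end{equation}

It remains to build $T_J$ from $T(W)$. Put $z_j=A$ for $j\in J$ and $z_j=B$ for
$j\notin J$. For each $j$, add a label $x'_j$ on $\{-X_1,-X_2,z_j\}$ and a label
$y'_j$ on $\{-Y_1,-Y_2,z_j\}$. As $\log K=n/m$, these two labels have total
price $\Lambda(-z_j)/m$, and $-z_j\in\{A,B\}$. The site $A$ now holds all the
indices on which $\partial_J$ depends, so composing with $\partial_J$ on the
input side is a local map at $A$. Likewise, composing with
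$\partial_{[m]\setminus J}$ on the output side is a local map at $B$. Erasing
the copies of $x'_j,y'_j$ added at $z_j$ then leaves $T_J$. Hence
\begin{equation}\label{eq:TJ-upper}
 P(T_J)\le P(T(W))+\max\{\Lambda(A),\Lambda(B)\}.
\end{equation}
Inequalities \eqref{eq:TJ-lower} and \eqref{eq:TJ-upper} give
\eqref{eq:organizing}.
\end{proof}

\section*{AI Disclosure}

The results and text of this paper were produced by Claude, an AI system made
by Anthropic. The proofs have not been refereed or formally verified.

\end{document}
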